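\documentclass[reqno,11pt]{article}

\usepackage{amsmath,amssymb}

\newtheorem{teo}{Theorem}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{definiz}[teo]{Definition}
\newtheorem{remark}[teo]{Remark}

\newcommand{\fine}{\hfill$\Box$\medskip}
\newcommand{\dimo}[1][]{\noindent\textbf{Proof#1}. }
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\AH}{\mathsf{A}}
\newcommand{\Sch}{\mathsf{S}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\sech}{\operatorname{sech}}
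\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Collapsed Einstein metrics on spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
For every $n\geq 10$, even or odd, the standard sphere $S^n$ is shown to
carry infinitely many pairwise non-homothetic Einstein metrics.
Together with B\"ohm's examples this gives infinitely many Einstein
metrics on every sphere of dimension at least five. The new metrics
collapse along circles. They are obtained from dihedral quotients of
$S^3\times S^{n-3}$ by gluing in families of Atiyah--Hitchin and
Schwarzschild metrics.
\end{abstract}

\section{Introduction}

This paper constructs infinitely many Einstein metrics on each sphere of
dimension at least ten, by a method that does not depend on the parity
of the dimension.

The starting point is not a sphere. Roughly speaking, we divide the
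Einstein product $S^3\times S^{n-3}$ by a dihedral group of order $2k$
and perform two surgeries on the quotient. However large $k$ is, the
result is the standard sphere, while the volume of the metric is of
order $1/k$.
\medskip

The homogeneous Einstein metrics on spheres were classified by Ziller
\cite{ziller}; non-round ones occur only in dimensions $4j+3$. B\"ohm
\cite{bohm} found infinitely many Einstein metrics on $S^n$ for
$5\leq n\leq 9$. In odd dimensions K\"ahler geometry is available.
Boyer, Galicki and Koll\'ar \cite{bgk} and Ghigi and Koll\'ar \cite{gk}
obtained many Einstein metrics by lifting K\"ahler--Einstein metrics
from the quotient of a sphere by a circle action. This line of work led
to infinitely many families on $S^5$, by Collins and Sz\'ekelyhidi
\cite{cs}, and on all $S^{2j+1}$ with $j\geq2$, by Liu, Sano and Tasin
\cite{lst}.

On an even-dimensional sphere every circle action has fixed points, and
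this approach breaks down. Besides B\"ohm's metrics on $S^6$ and $S^8$,
the literature contains a nearly K\"ahler metric on $S^6$ \cite{fh},
three metrics on $S^{10}$ \cite{nw} and two on $S^{12}$ \cite{bh,wang}.
All of them have cohomogeneity one. B\"ohm's mechanism for producing
infinite sequences stops in dimension nine, and we know of no infinite
family on a sphere of even dimension $n\geq10$. We prove the following.

\begin{teo}\label{main}
Let $n\geq10$. For infinitely many positive integers $k$ there is a
metric $g_k$ on the standard sphere $S^n$ such that
\[
\Ric(g_k)=2g_k,\qquad \lim_{k\to\infty}k\cdot\vol(S^n,g_k)\in(0,\infty).
\]
\end{teo}

\begin{cor}\label{all}
For every $n\geq5$ the standard sphere $S^n$ carries infinitely many
pairwise non-homothetic Einstein metrics of positive scalar curvature.
For $n\geq10$ its moduli space of Einstein metrics has infinitely many
connected components.
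\end{cor}

Set $N=n-3$. The manifold $(S^3/\Z_k)\times S^N$ is a bundle of short
circles over $S^2\times S^N$. We divide further by an involution which
reverses the circles and whose fixed set $Z$ in the base has codimension
three. The singularities over $Z$ are replaced by a family of
Atiyah--Hitchin manifolds; this changes the circle bundle by a monopole.
Next we choose a minimal $2$-sphere $Y$ in the base, disjoint from $Z$
and of degree two over $S^2$. Along $Y$ we replace $\R^N\times S^1$ by
the Riemannian Schwarzschild manifold $S^{N-1}\times\R^2$. This removes
all the homology, including the torsion that depends on $k$.

The first gluing is unobstructed. The second meets two difficulties. The
Schwarzschild metric can be translated, which forces $Y$ to be minimal
and nondegenerate. It also has a negative mode, which resonates with the
Laplacian of $Y$ for some values of $k$. Symmetry makes the relevant
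spectrum of $Y$ one-dimensional, and a suitable choice of $Y$ ensures
that infinitely many $k$ are not resonant.

Several ingredients come from earlier work. Atiyah--Hitchin manifolds
were glued into collapsing circle bundles, in dimension four, by Foscolo
\cite{foscolo}; see also \cite{ss}. Bending a thin Schwarzschild brane
along a minimal submanifold is the ``blackfold'' idea of Emparan,
Harmark, Niarchos and Obers \cite{ehno}, developed perturbatively in
\cite{ce}. The negative mode is that of \cite{gpy,gl}; see \cite{ks} for
general dimension. Similar resonances occur for constant mean curvature
tubes \cite{mp}. Collapsing sequences of positive Einstein metrics on
four-manifolds of growing topology were recently constructed by Ozuch
\cite{ozuch}. We need precise forms of the statements on the
Schwarzschild metric, so these are proved below.

\section{Two Ricci-flat models}

Throughout, $n\geq10$ and $N=n-3\geq7$. Laplacians are nonnegative
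operators, and $\Delta_L$ is the Lichnerowicz Laplacian. Put
$\delta^*W=\frac12\Lie_Wg$ and $\beta h=\delta h+\frac12d\tr h$. The
linearization of $\Ric$ is $\frac12\Delta_L-\delta^*\beta$, and
$2\beta\delta^*=\nabla^*\nabla-\Ric$; see \cite[Ch.~1]{besse}. On a
Ricci-flat manifold we write $P=\Delta_L$.

The end of each model is, up to a double cover, a circle bundle over the
complement of a ball in a Euclidean space with coordinate $x$. The
length of the fibres tends to $2\pi$. Let $r\geq1$ be a smooth invariant
function equal to $|x|$ on the end. A \emph{chart of scale $r$} is
obtained by taking a ball of radius $cr$ in the base, unwrapping the
circles over it, and dividing the metric by $r^2$. Here $c$ is small and
fixed; where $r$ is bounded we use ordinary balls. These charts have
uniformly bounded geometry.

The first model is the Atiyah--Hitchin manifold $\AH$. We use the
following facts, see \cite{ah} and \cite[\S3]{foscolo}.
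\begin{itemize}
\item[a)] $\AH$ is a complete hyperk\"ahler $4$-manifold with an
isometric action of $SO(3)$. Let $\mathcal M\to\R^3\setminus0$ be the
unit circle bundle of the pull-back of $(TS^2)^{\otimes2}$, and $\theta$
its invariant connection form. The differential of the antipodal map
gives an involution $\sigma$ of $\mathcal M$ with
$\sigma^*\theta=-\theta$. The end of $\AH$ is that of
$\mathcal M/\sigma$, and up to exponentially decaying terms
$g_\AH=(1-2/r)|dx|^2+(1-2/r)^{-1}\theta^2$.
\item[b)] $\AH$ retracts onto $\RP^2$. If its end is closed with the disc
bundle $\DD'\to\RP^2$ of the circle bundle $\mathcal M|_{S^2}/\sigma$,
the result is $S^4$.
\item[c)] The $L^2$ harmonic $2$-forms on the double cover of $\AH$ are
the multiples of one form, whose de Rham class is not zero
\cite[\S4.2]{hitchin}. As $H^2(\AH,\R)=0$, there is no nonzero $L^2$
harmonic $2$-form on $\AH$.
\end{itemize}

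The second model is the Schwarzschild manifold
$\Sch=\R^2\times S^{N-1}$, with
\[
g_\Sch=(1-s)\,d\psi^2+\frac{dr^2}{1-s}+r^2g_{S^{N-1}},\qquad
s=\Bigl(\frac{r_h}{r}\Bigr)^m,\quad m=N-2 .
\]
Here $r\geq r_h=m/2$ and $\psi\in\R/2\pi\Z$. The group $O(2)\times O(N)$
acts by isometries. Fix a cut-off function $\chi(r)$ which is $0$ near
$r_h$ and $1$ for large $r$. Let $\OO^p$ be the space of
circle-invariant tensors with $|\nabla^ju|\leq C_jr^{p-j}$ for all $j$.
On the end, $g_\Sch-d\psi^2-|dx|^2\in\OO^{2-N}$. For every real $\gamma$
one computes
\begin{equation}\label{barrier}
\Delta s^\gamma=m^2r^{-2}\,\gamma(1-\gamma+\gamma s)\,s^\gamma .
\end{equation}
For $0<\gamma<1$ this is a barrier. Kato's inequality, the maximum
principle and Schauder estimates give, on every tensor bundle,
\begin{equation}\label{lap}
\nabla^*\nabla:\OO^p\longrightarrow\OO^{p-2}\quad\text{is bijective for }
2-N<p<0 .
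\end{equation}
In particular, for $v\in\R^N$ there is a harmonic function
$\hat x_v\in\chi\ip vx+\OO^{3-N}$. Put
\[
\kappa(v)=\Hess\hat x_v\in\OO^{1-N}.
\]
This tensor is trace-free and divergence-free, and $P\kappa(v)=0$. It is
nonzero for $v\neq0$, since $\Sch$ has no parallel vector field.

\begin{prop}\label{spectrum}
The $L^2$ kernel of $P$ on $\Sch$ is $\{\kappa(v):v\in\R^N\}$. The
negative spectrum consists of one simple eigenvalue $-\lambda$. Its
eigentensor $\eta$ is $O(2)\times O(N)$-invariant and decays
exponentially.
\end{prop}
\dimo Rescale so that $r_h=1$; then $\psi$ has period $4\pi/m$. Write
$g_\Sch=g_1+g_2$ according to the two factors, and let $\Theta$ be the
unit tensor proportional to $(m+1)g_1-2g_2$. The curvature operator is
diagonal. The sectional curvatures are $sr^{-2}$ times $m(m+1)/2$,
$-m/2$ and $1$ for planes tangent to $\R^2$, mixed, and tangent to the
sphere. It follows that $P=\nabla^*\nabla-sr^{-2}\mathcal R$, where
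$\mathcal R$ equals $m(m+3)$ on $\Theta$, $m$ on mixed tensors, $0$ on
the metric, and is negative on the trace-free tensors of either factor.

Write $h=f\Theta+h'$ with $h'\perp\Theta$. Derivatives along $\R^2$
annihilate $\Theta$. For an orthonormal frame $e_i$ of the sphere
directions, the $\nabla_i\Theta$ are mutually orthogonal, of squared
length $\frac{m+3}{m+1}(1-s)r^{-2}$. The $\Theta$-component of
$\nabla_ih$ is $e_if-\ip{h'}{\nabla_i\Theta}$. We have
$(a-a')^2\geq\frac34a^2-3a'^2$, and $3\frac{m+3}{m+1}\leq4$ because
$m\geq5$. Hence $Q(h)=\int\ip{Ph}h$ is at least $Q_1(f)+Q_2(h')$, where
\begin{align*}
Q_1(f)&=\int|d_1f|^2+\tfrac34|d_2f|^2-m(m+3)sr^{-2}f^2,\\
Q_2(h')&=\int\bigl|d_1|h'|\bigr|^2-\bigl(4(1-s)+ms\bigr)r^{-2}|h'|^2,
\end{align*}
and $d_1,d_2$ are the differentials along the two factors. By
\eqref{barrier}, for all $\gamma$ and compactly supported $\phi$,
\begin{equation}\label{hardy}
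\int(1-s)(\partial_r\phi)^2\geq
\int m^2r^{-2}\gamma(1-\gamma+\gamma s)\,\phi^2 .
\end{equation}
Taking $\gamma=\frac12$ shows that $Q_2$ is positive, since
$m^2(1+s)/4>4(1-s)+ms$ on $[0,1]$.

Split $f$ into three pieces, orthogonal for each term of $Q_1$. The
first has mean zero on every circle. For it the $\psi$-derivative
contributes at least $\int m^2f^2/4(1-s)\geq\int m^2sr^{-2}f^2$. So does
the radial derivative, by \eqref{hardy} with $\gamma=1$. As
$2m^2>m(m+3)$, the form $Q_1$ is positive on this piece.

The second piece is circle-invariant and involves spherical harmonics of
degree at least $2$, so $\int|d_2f|^2\geq2(m+2)\int r^{-2}f^2$. Take
$\gamma=1+3/(2m)$ in \eqref{hardy}. The total coefficient of $r^{-2}f^2$
is then linear in $s$, with value $3/4$ at $s=0$ and $3$ at $s=1$. So
$Q_1$ is positive here too.

The third piece is circle-invariant and of spherical degree at most $1$.
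It is described by $N+1$ radial functions $\phi$. For such a function
\[
\frac{\int|d\phi|^2}{\int sr^{-2}\phi^2}
=m^2\,\frac{\int_0^1(1-s)\phi_s^2\,ds}{\int_0^1\phi^2\,ds/s}.
\]
The operator $-s\partial_s(1-s)\partial_s$ is triangular on the
monomials $s^j$, $j\geq1$, with eigenvalues $j^2$, and these monomials
span a dense subspace of $L^2(ds/s)$. If $\phi$ is orthogonal to $s$,
the quotient is therefore at least $4m^2>m(m+3)$.

Thus $Q(h)\geq c\int sr^{-2}|h|^2$ on a subspace of $H^1$ of codimension
$N+1$, and the spectral subspace of $(-\infty,0]$ has dimension at most
$N+1$. It contains the $\kappa(v)$. Moreover $Q(s\Theta)$ is a positive
multiple of
\[
\int_0^1\bigl(-3ms+(m+3)(1-s)\bigr)ds<0 .
\]
This proves the statements on the spectrum. The invariant tensor
$s\Theta$ is not orthogonal to $\eta$, so $\eta$ is invariant. Its
exponential decay follows from the maximum principle. \fine

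\begin{cor}\label{solve}
Let $3-N\leq p<0$. Every symmetric $2$-tensor $f\in\OO^{p-2}$ on $\Sch$
can be written as $f=Pu+\kappa(v)$ with $u\in\OO^p$. Here $\kappa(v)$ is
the orthogonal projection of $f$ to the kernel, and $u$ can be chosen to
depend linearly, continuously and equivariantly on $f$.
\end{cor}
\dimo The curvature is $O(r^{-N})$. By \eqref{lap}, $P$ is therefore
Fredholm of index zero on the corresponding weighted H\"older spaces,
and its kernel lies in $\OO^{3-N}\subset L^2$. So the kernel consists of
the $\kappa(v)$. The image is orthogonal to them, hence equals their
annihilator. Normalize $u$ to be orthogonal to all $r^{-N}\kappa(v)$.
\fine

Let $\NN$ be the span of $\eta$ and the $\kappa(v)$. The first step in
the next proof is a known device, cf.\ \cite[Appendix A]{walpuski}.

\begin{prop}\label{liouville}
Let $h$ be a symmetric $2$-tensor with $|h|\leq Cr^{-1/2}$.
\begin{itemize}
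\item[(a)] If $Ph=0$ on $\AH\times\R^{n-4}$, then $h=0$.
\item[(b)] Suppose that on $\Sch\times\R^2$ the map $y\mapsto Ph(\cdot,y)$
is bounded and continuous with values in $\NN$. Then $h(\cdot,y)\in\NN$
for all $y\in\R^2$.
\end{itemize}
\end{prop}
\dimo Let $M$ be either model and $y$ the flat coordinate. Then
$P=P_M+\Delta_y$, where $P_M$ is $\Delta_L$ on $S^2T^*M$ and
$\nabla^*\nabla$ on the other components. Suppose that $Pu=0$, that
$u(\cdot,y)$ is bounded in $L^2(M)$, and that it lies in a closed
subspace on which $P_M\geq0$. By elliptic estimates all derivatives of
$u$ are bounded in $L^2(M)$. We have
\[
-\tfrac12\Delta_y\|u\|^2=\|\nabla_yu\|^2+\ip{P_Mu}u\geq\|\nabla_yu\|^2 .
\]
So the mean of $\|\nabla_yu\|^2$ over a ball of radius $T$ is
$O(T^{-2})$. The same formula for $\nabla_yu$ shows that
$\|\nabla_yu\|^2$ is subharmonic. Hence $u$ is independent of $y$ and
$P_Mu=0$.

In case (b), $\Delta|h|\leq Cr^{1-N}$. The maximum principle on slabs
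$r_1\leq r\leq r_2$, with barrier $r^{3-N}$, gives $|h|\leq Cr^{3-N}$.
As $N\geq7$, this is square integrable on $\Sch$. Subtract from $h$ its
fibrewise orthogonal projection to $\NN$. The difference vanishes by the
previous paragraph and Proposition \ref{spectrum}.

In case (a), the trace-free part of $S^2T^*\AH$ is
$\Lambda^+\otimes\Lambda^-$, with $\Lambda^+$ trivial and flat. On it
$P_M$ is the Hodge Laplacian on three copies of $\Lambda^-$. So
$P_M\geq0$. Interior estimates in charts of scale $r$ give
$|\nabla_y^2h|\leq Cr^{-5/2}$, which is square integrable on $\AH$.
Thus $\nabla_y^2h$ is independent of $y$, and so is $h$, being bounded.
The components on which $P_M=\nabla^*\nabla$ vanish by the maximum
principle.

There remains an anti-self-dual form $\omega=O(r^{-1/2})$ with
$\Delta\omega=0$. The curvature is $O(r^{-3})$, so the barrier
$r^{-3/4}$ gives $\omega=O(r^{-3/4})$, with corresponding bounds on the
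derivatives. Integration by parts now shows that $d\omega=0$. On the
double cover of the end let $\bar\omega$ be the circle average of
$\omega$. The derivative bounds imply that $\omega-\bar\omega$ decays
faster than any power of $r$. The contraction of $\bar\omega$ with the
generator of the circle is closed, so it equals $d\phi$ for a function
$\phi=O(r^{1/4})$ outside a ball in $\R^3$. By anti-self-duality,
$\bar\omega=\theta\wedge d\phi\pm *d\phi+O(r^{-7/4})$. Then
$d\bar\omega=0$ gives $\Delta_{\R^3}\phi=O(r^{-11/4})$. Hence
$\phi=\mathrm{const}+O(r^{-3/4})$ and $\omega=O(r^{-7/4})$. So
$\omega\in L^2$, and $\omega=0$ by c). \fine

\section{A minimal sphere in $S^2\times S^N$}

Put $R^2=(N-1)/2$, and let $b_0$ be the product metric on
\[
B=S^2(\tfrac12)\times S^N(R)\subset
(\C\times\R)\times(\C\times\C\times\R\times\R^{N-4}).
\]
We use coordinates $(z_1,a_1;z_2,z_3,a_2,a')$ and put
$\xi=(a_1,z_2)\in\R^3$. Let $\sigma$ be the involution that changes the
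sign of $\xi$. Its fixed set is $Z=\{\xi=0\}=S^1\times S^{N-2}$.

Fix an odd integer $\ell\geq3$. Let $K$ be the group generated by the
rotations
\[
(z_1,z_2,z_3)\mapsto(e^{2i\varphi}z_1,e^{i\ell\varphi}z_2,e^{i\varphi}z_3),
\]
by $a'\mapsto-a'$, and by
$\tau:(z_1,a_1,z_2,z_3)\mapsto(\bar z_1,-a_1,-\bar z_2,\bar z_3)$. It
commutes with $\sigma$, and it acts through $SO(3)$ both on $S^2$ and on
$\xi$. From now on \emph{invariant} means invariant under $K$ and
$\sigma$.

Set $\Omega=\ell\cosh t\cosh\ell t-\sinh t\sinh\ell t$. Define a curve
$\gamma(t)$ by $a'=0$ and
\begin{gather*}
z_1=\tfrac12\sech2t,\qquad a_1=\tfrac12\tanh2t,\\
(z_2,z_3,a_2)=\frac R\Omega\Bigl(\sqrt{\ell^2-1}\cosh t,\
\sqrt{\ell^2-1}\sinh\ell t,\ \ell\sinh t\sinh\ell t-\cosh t\cosh\ell t\Bigr).
\end{gather*}
Let $Y$ be the closure of the surface obtained by rotating $\gamma$,
with coordinates $(t,\varphi)$. Its second component is one of the
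classical equivariant minimal spheres in $S^4$, cf.\ \cite{ejiri}. Let
$J$ be the linearization of the mean curvature vector at $Y$.

\begin{prop}\label{minimal}
$Y$ is an invariant embedded minimal $2$-sphere in $B\setminus Z$, on
which $\sigma$ is the antipodal map. Its projection to $S^2$ is a double
cover branched at the poles. The operator $J$ is invertible on invariant
normal fields.
\end{prop}
\dimo One checks that $z_2^2+z_3^2+a_2^2=R^2$. Since $\Omega$ is the
Wronskian of $\cosh t$ and $\sinh\ell t$, the functions $z_2,z_3,a_2$
satisfy $\phi''+2(\log\Omega)''\phi=j^2\phi$ with $j=\ell,1,0$
respectively. This is Crum's formula \cite{crum}, and is also easily
verified directly. So both components of the parametrization are
harmonic maps. They are smooth in the coordinates $e^{\mp t+i\varphi}$
at the poles. Harmonic maps of $S^2$ are conformal, so $Y$ is minimal.

The first component is an immersion away from the poles, and $z_3$ is a
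local coordinate at the poles. Two points with the same first component
differ by $\varphi\mapsto\varphi+\pi$, which changes the sign of
$z_2\neq0$. So $Y$ is embedded. It misses $Z$ since $a_1=0$ forces
$t=0$, where $z_2\neq0$. The maps $\sigma$ and $\tau$ act by
$(t,\varphi)\mapsto(-t,\varphi+\pi)$ and $(-t,\pi-\varphi)$.

Let $\Sigma=S^1\times S^2$ be the set where $a'=0$ and the $z_j$ are
real. It is the common fixed set of $\sigma\tau$ and $a'\mapsto-a'$. Put
$U=4z_1^2+\ell^2z_2^2+z_3^2$. Rotating a curve in $\Sigma$ gives a
minimal surface exactly when the curve is a geodesic of $Ub_0$. With the
parameter for which $|\gamma'|^2=U$, the geodesic equation is
\begin{equation}\label{newton}
\nabla_t\gamma'=\tfrac12\operatorname{grad}U .
\end{equation}
Let $e$ be an invariant normal field with $Je=0$. Along $\gamma$ it is
tangent to $\Sigma$. At the poles there is no nonzero invariant vector,
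so $e=O(\exp(-|t|))$. The field $e+p(t)\gamma'$ preserves
$|\gamma'|^2=U$ to first order if
$p'|\gamma'|^2=2\ip e{\II(\gamma',\gamma')}$, where $\II$ is the second
fundamental form of $Y$. Take $p(0)=0$; then $p$ is odd and bounded. So
$e+p\gamma'$ solves the linearization of \eqref{newton} and tends to $0$
as $t\to\infty$. It is symmetric under the reflection
$(t,a_1,z_3)\mapsto(-t,-a_1,-z_3)$.

The limit of $\gamma$ is a hyperbolic equilibrium of \eqref{newton}, so
the decaying solutions of the linearized equation form a space of
dimension three. In the formulas for $\gamma$ replace the arguments
$2t$, $\ell t$, $t$ by $2(t-t_1)$, $\ell(t-t_2)$, $t-t_3$. This gives a
family of solutions of \eqref{newton}. Its three derivatives decay, and
they are independent, as one sees from the leading coefficients of
$z_1,z_2,z_3$ at infinity. The reflection sends $t_i$ to $-t_i$, so all
three are antisymmetric. Hence $e=0$. As $J$ is elliptic and
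self-adjoint, it is invertible. \fine

\begin{lemma}\label{length}
Let $L=L(\ell)$ be the distance in $Y$ from the equator to a pole. There
is an odd $\ell\geq3$ such that $4\sqrt\lambda\,L/\pi\notin\Z$.
\end{lemma}
\dimo We have $L=\int_0^\infty(p^2+q^2)^{1/2}dt$, where
$p=(\sech^22t+z_3^2)^{1/2}$ and $q=\ell z_2$. Uniformly in $t$,
\[
z_2=R\sech\ell t\,(1+O(1/\ell)),\qquad
z_3=R\tanh\ell t\,\sech t\,(1+O(1/\ell)).
\]
So $\int_0^\infty(p+q)=L_\infty+O(1/\ell)$ for a constant $L_\infty$.
The difference $p+q-(p^2+q^2)^{1/2}$ lies between $\frac12\min(p,q)$ and
$\min(p,q)$. The integral of $\min(p,q)$ is comparable to
$(\log\ell)/\ell$, because $q$ is comparable to $\ell e^{-\ell t}$, and
$p$ is bounded and is bounded below on $[0,1]$. Hence
$L(\ell)\to L_\infty$, and $L(\ell)<L_\infty$ for large $\ell$. Such a
sequence is not contained in a closed discrete set. \fine

We fix such an $\ell$ once and for all.

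\section{Spheres as singular circle bundles}

Let $k$ be a positive multiple of $4$ and $\eps=1/k$. Let $U_k$ be the
unit circle bundle of
\begin{equation}\label{bundle}
(TS^2)^{\otimes k/2}\otimes(\xi/|\xi|)^*(TS^2)^{\otimes2}
\longrightarrow B\setminus Z,
\end{equation}
where the first factor is pulled back from $S^2(\frac12)$. Taking
differentials lifts $K$ linearly and $\sigma$ antilinearly, and the
lifts commute. Let $\vartheta_k$ be $\eps$ times the natural connection
form. Then $d\vartheta_k=F_0+\eps\,\xi^*d\theta$, where $F_0$ is the
curvature of the Hopf bundle. Without the second factor in
\eqref{bundle}, $b_0+\vartheta_k^2$ would be the product metric on
$(S^3/\Z_k)\times S^N(R)$, which has $\Ric=2g$.

Near $Z$ identify $B$ with an open set in $Z\times\R^3$, using $\xi$ and
the nearest point projection. Trivialize the first factor of
\eqref{bundle} by the $(k/2)$-th power of the unit tangent field to the
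parallels of $S^2$. This section is invariant, since $k/2$ is even. With
$x=k\xi$, the quotient $U_k/\sigma$ is identified near $Z$ with an open
set in $Z\times\mathcal M/\sigma$.

\begin{definiz}
$X'_k$ is the closed $n$-manifold obtained from $U_k/\sigma$ by removing
the part over a small tube around $Z$ and inserting $Z$ times a compact
core of $\AH$. The manifold $X_k$ is obtained from $X'_k$ by replacing
the $(D^N\times S^1)$-bundle over $Y/\sigma$, which lies over a tube
around $Y$, by the associated $(S^{N-1}\times D^2)$-bundle.
\end{definiz}
The group $K$ acts on both manifolds.

\begin{prop}\label{topology}
$X_k$ is diffeomorphic to the standard sphere $S^n$.
\end{prop}
\dimo Let $B_0$ be the quotient by $\sigma$ of the complement in $B$ of
open tubes around $Z$ and $Y$. Its boundary components are
$Z\times\RP^2$ and a sphere bundle over $Y/\sigma$. Let $\DD\to B_0$ be
the disc bundle of $U_k/\sigma$. Over $Z\times\RP^2$ it is
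$Z\times\DD'$, and by b) we have $\DD'\subset S^4=\partial D^5$. Glue
$Z\times D^5$ to $\DD$ along $Z\times\DD'$ and round the corners. This
gives a compact smooth manifold $V$ with $\partial V=X_k$. Up to
homotopy, $V$ is $B_0$ with $Z\times\mathrm{cone}(\RP^2)$ attached, so
\[
V\simeq(B\setminus Y)/\sigma .
\]

The space $B\setminus(Y\cup Z)$ is simply connected. So
$\pi_1(B_0)=\Z/2$, generated by a loop in $\RP^2$, and $V$ is simply
connected. In $X_k$ the circle fibre bounds a disc over the boundary of
the tube around $Y$. The kernel of
$\pi_1(\partial\DD')\to\pi_1(\AH)$ maps onto $\pi_1(\RP^2)$, since $S^4$
is simply connected; and $\pi_1(\partial\DD')\to\pi_1(\AH)$ is onto. By
van Kampen's theorem $X_k$ is simply connected.

Take homology with coefficients in a field of characteristic different
from $2$. As $Y\to S^2$ has degree two, $H^*(B,Y)$ has rank one in
degrees $N$ and $N+2$ and vanishes otherwise. By duality, the reduced
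homology of $B\setminus Y$ is $H_2(B\setminus Y)=H_2(B)$. On this group
$\sigma$ acts by $-1$, so $V$ is acyclic.

Now take coefficients $\Z/2$. Consider $S^2\vee S^N\subset B$, based at
a point of $Z$. Its quotient by $\sigma$ is $D^2\vee S^N$, and the rest
of $B/\sigma$ is $\R^{N-1}\times(\R^3/\pm1)$. The one-point
compactification of the latter is the $N$-fold suspension of $\RP^2$. So
$\tilde H_*(B/\sigma)$ has total rank at most three. By the Thom
isomorphism,
\[
H_*\bigl(B/\sigma,(B\setminus Y)/\sigma\bigr)=H_{*-N}(\RP^2)
\]
has total rank three. Let $C$ be a point of the equator of $S^2$, the
equator, or $S^2$. The cycle $(C\times S^N)/\sigma$ meets $Y/\sigma$
transversally in a point, in $\RP^1$, or in $\RP^2$. Hence
$\tilde H_*(B/\sigma)$ maps isomorphically to the relative homology, and
$V$ is again acyclic.

So $V$ is contractible with simply connected boundary. By the
$h$-cobordism theorem it is diffeomorphic to a disc
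\cite[\S9]{milnor}. \fine

\section{Basic estimates for collapsed metrics}

We scale the metrics on $X'_k$ and $X_k$ by $k^2$, so that the circles
have length about $2\pi$. Accordingly put
\[
E(g)=\Ric(g)-2\eps^2g,\qquad P_g=\Delta_L-4\eps^2 .
\]
Then $\beta E(g)=0$, and the linearization $E'_g$ satisfies
\begin{equation}\label{linear}
E'_g(h)=\tfrac12P_gh-\delta^*\beta h,\qquad
E'_g(\delta^*W)=\tfrac12\Lie_WE(g).
\end{equation}
All tensors on these manifolds are taken $K$-invariant, and all
constants are independent of $k$. We write $O(\eps^\infty)$ for a term
which, with all its derivatives, is smaller than any power of $\eps$.

Let $r$ be a weight which equals the function $r$ of $\AH$ near $Z$,
equals that of $\Sch$ near $Y$ in the case of $X_k$, and is comparable
to $k$ elsewhere. All the metrics below have uniformly bounded geometry
in charts of scale $r$. Fix $\alpha\in(0,1)$. Measure the components of
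tensors in orthonormal frames, and their derivatives in these charts,
and put
\[
\|h\|=\sup r^{1/2}|h|_{C^{2,\alpha}},\qquad
\|f\|_*=\sup r^{5/2}|f|_{C^{0,\alpha}} .
\]
The Schauder estimates give
\begin{equation}\label{schauder}
\|h\|\leq C\bigl(\|P_gh\|_*+\sup r^{1/2}|h|\bigr).
\end{equation}

\begin{lemma}\label{perturb}
There are $c,C>0$ with the following property. Suppose that $M\geq1$,
that $\|h\|\leq M\|P_gh\|_*$ for all $h$, and that
$\|E(g)\|_*\leq cM^{-2}$. Then there is a smooth $h$ with
$\|h\|\leq CM\|E(g)\|_*$, $E(g+h)=0$ and $\delta^*_{g+h}\beta_gh=0$.
\end{lemma}
\dimo The operator $P_g$ is self-adjoint and injective, hence
invertible. The equation
\begin{equation}\label{gauged}
E(g+h)+\delta^*_{g+h}\beta_gh=0
\end{equation}
has the form $E(g)+\frac12P_gh+Q(h)=0$. Since $r\geq1$, for small $h,h'$
we have $\|Q(h)-Q(h')\|_*\leq C(\|h\|+\|h'\|)\|h-h'\|$. The contraction
principle gives a solution with the stated bound, and it is smooth by
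elliptic regularity.

Put $W=\beta_gh$ and $\hat E=E(g+h)=-\delta^*_{g+h}W$. Applying
\eqref{linear} to $g+h$ and using $\beta\hat E=0$ gives
$(P_{g+h}+\Lie_W)\hat E=0$. This operator differs from $P_g$ by one of
norm at most $C\|h\|\leq Cc/M$. So it is injective for small $c$, and
$\hat E=0$. \fine

\begin{lemma}\label{background}
The operator $\Delta_L-4$ on $S^3\times S^N(R)$ has no kernel.
\end{lemma}
\dimo On multiples of the metric of either factor, $\Delta_L$ is the
Laplacian on functions. The eigenvalues are $0,3,8,\dots$ on $S^3$, and
$0$, $2N/(N-1)$, $4(N+1)/(N-1),\dots$ on $S^N(R)$. No sum of two of them
is $4$. On mixed tensors the eigenvalues are sums of eigenvalues of the
two Hodge Laplacians on $1$-forms, so they exceed $3+2$. On trace-free
tensors of a factor of dimension $j$, we have
$\Delta_L=\nabla^*\nabla+4j/(j-1)>4$. \fine

\begin{prop}\label{first}
For large $k$ there is a metric $g'_k$ on $X'_k$ with $E(g'_k)=0$, at
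distance $O(\eps^{1/2})$ in the norm $\|\cdot\|$ from the metric $g'$
defined below. Over a fixed neighbourhood of $Y$ it differs by
$O(\eps^\infty)$ from a circle-invariant metric
\[
\bar g=k^2\rho^2(b+\vartheta^2).
\]
Here $b$ is a metric and $\rho$ a function on the base, and $k\vartheta$
is a connection form. With $F=d\vartheta$, the triple
$k\bigl((b,\rho,F)-(b_0,1,F_0)\bigr)$ converges in $C^\infty$ as
$k\to\infty$.
\end{prop}
\dimo Near $Z$ we have $b_0=g_Z+|d\xi|^2+O(|\xi|^2)$. Also
$\vartheta_k-\eps\theta$ is a smooth $1$-form on the base which is
independent of $k$ and vanishes along $Z$. Hence
\[
T=k^2(b_0+\vartheta_k^2)-(k^2g_Z+|dx|^2+\theta^2)
\]
is $O(\eps r)$, with all derivatives, in charts of scale $r$. Let $\chi$
vanish on a core of $\AH$ and equal $1$ for large $r$. Near $Z$ put
$g'=k^2g_Z+g_\AH+\chi T$. Where $\chi=1$ this is
$k^2(b_0+\vartheta_k^2)+(g_\AH-|dx|^2-\theta^2)$. We extend it to $X'_k$
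by cutting off the second summand at a fixed small value of $|\xi|$.

In a chart of scale $r$ near $Z$, with $r$ large, we can write
$g'=g_{\rm fl}+q_1+q_2+O(\eps)$. Here $g_{\rm fl}$ is flat,
$g_{\rm fl}+q_1$ is locally isometric to $k^2$ times the metric of
$S^3\times S^N(R)$, and $g_{\rm fl}+q_2$ is locally isometric to
$\R^{n-4}\times\AH$. Moreover $q_1=O(\eps r)$ and $q_2=O(1/r)$. The
cross terms are $O(\eps)$, so $E(g')=O(\eps r^{-2})$. The same bound is
clear where $r$ is bounded or comparable to $k$. Thus
$\|E(g')\|_*\leq C\eps^{1/2}$.

We claim that $\|h\|\leq C\|P_{g'}h\|_*$. If not, by \eqref{schauder}
there are $k\to\infty$ and tensors with $\|h\|=1$, $\|P_{g'}h\|_*\to0$,
and $r^{1/2}|h|\geq c$ at some point. Rescale the metric by the value of
$r^{-2}$ at that point and $|h|$ by the value of $r^{1/2}$. A
subsequence has a nonzero limit. There are three cases.
\begin{enumerate}
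\item $r$ stays bounded. The limit contradicts Proposition
\ref{liouville}(a).
\item $r\to\infty$ and $\eps r\to0$. The circles shrink, so the limit is
constant along them. Its components are harmonic functions on
$(\R^3\setminus0)\times\R^{n-4}$, bounded by $C|x|^{-1/2}$. They extend
harmonically across $x=0$, are then bounded, and so vanish.
\item $r$ is comparable to $k$. The limit is a tensor on the complement
of the preimage of $Z$ in $S^3\times S^N(R)$, invariant under the Hopf
action and killed by $\Delta_L-4$. It is $O(|\xi|^{-1/2})$, so the
singularity, of codimension three, is removable. This contradicts Lemma
\ref{background}.
\end{enumerate}
Lemma \ref{perturb} now gives $g'_k=g'+h$ with $\|h\|\leq C\eps^{1/2}$.

Over compact subsets of $B\setminus Z$ return to the scale of $b_0$, and
use the connection to identify circle-invariant tensors for different
$k$. There $kE(g')$ converges in $C^\infty$ to a tensor $e_\infty$. Also
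$k|h|\leq C|\xi|^{-1/2}$, and by \eqref{gauged} all derivatives of $kh$
are locally bounded. Any limit $h_\infty$ of $kh$ is circle-invariant
and solves $(\Delta_L-4)h_\infty=-2e_\infty$. As in case 3, there is at
most one such solution of size $O(|\xi|^{-1/2})$. So $kh$ converges.
Finally, $h$ has bounded derivatives of all orders and period $2\pi\eps$
along the fibres. It therefore differs from its circle average by
$O(\eps^\infty)$. Take $\bar g$ to be the average of $g'_k$. \fine

\section{Approximate solutions along the minimal sphere}\label{approx}

In this section we work invariantly on the double cover, over a
neighbourhood of $Y$ in $B$. Let $Y'$ be an invariant surface close to
$Y$. Its normal bundle for $b$ and the circle bundle $U_k|_{Y'}$ define
a bundle $\mathcal S\to Y'$ with fibre $\Sch$ and a connection. Using
the connection, put $G^0=k^2b|_{Y'}+g_\Sch$. We consider the \emph{tube}
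$r\leq r_0k$ in $\mathcal S$, where $r_0$ is a small constant that may
be decreased finitely many times.

The map $x\mapsto\exp_y(\eps x)$, and parallel transport in $U_k$ along
normal geodesics, embed the part $r>r_h$ of the tube in $U_k$. In these
coordinates
\[
\bar g=\rho(y)^2\bigl(k^2b|_{Y'}+|dx|^2+d\psi^2+T(y,\eps x)\bigr).
\]
The components of $T$ are smooth and $T(y,0)=0$. The linear part of $T$
depends linearly on the values at $y$ of $\II$, $F$ and $d\log\rho$,
where $\II$ is the second fundamental form of $Y'$. The term involving
$\II$ is $-2\ip\II{\eps x}$, in the horizontal directions. Our first
approximation is
\[
G_0=\rho(y)^2(G^0+\chi T).
\]

Let $\nabla_\Sch$ be the derivative along the fibres. Let $\nabla_Y$ be
the derivative defined by the connection, along $b$-unit vectors of
$Y'$, and put $D=\eps\nabla_Y$. We now write $\OO^p$ for families of
circle-invariant tensors on the tube whose components, in
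$G^0$-orthonormal frames, satisfy
\[
|\nabla_Y^i\nabla_\Sch^ju|\leq C_{ij}r^{p-j}.
\]
Since $\eps\OO^p\subset\OO^{p-1}$, both $\nabla_\Sch$ and $D$ lower $p$
by one. The curvature of the connection, evaluated on $G^0$-unit
vectors, is the sum of $\eps F\partial_\psi$ and $\eps^2$ times a
rotation field. So the Levi-Civita connection of $G^0$ is
$(\nabla_\Sch,D)$ up to a term in $\eps\OO^0+\eps^2\OO^1$.

\begin{prop}\label{formal}
For large $k$ there are an invariant surface $Y_k$ and an invariant
metric $G$ on the tube over $Y_k$ such that
\begin{itemize}
\item[(a)] $Y_k$ is the normal graph over $Y$ of a field $\eps v_k$, and
$v_k$ converges in $C^\infty$;
\item[(b)] $G-G_0\in\eps\OO^{3-N}$;
\item[(c)] $E(G)\in\eps^5\OO^{5-N}$.
\end{itemize}
\end{prop}
\dimo \emph{The expansion.} Formulas for circle-invariant tensors are
local on the base. We may therefore treat $\eps$ for the moment as a
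parameter independent of $(b,\rho,F)$ and $Y'$. Say that a tensor has
\emph{order} $p$ if for every $i$ it lies in
$\sum_{j<i}\eps^ju_j+\eps^i\OO^{p+i}$, where the $u_j\in\OO^{p+j}$ are
independent of $\eps$ and defined on the whole fibre. By Taylor's
formula $\chi T$ has order $0$. Orders add under products, and a
covariant derivative lowers the order by one. Where $\chi=1$, the
difference $G_0-\bar g$ has order $2-N$.

For $u=\sum_{j=1}^4\eps^ju_j$ with $u_j\in\OO^{j+2-N}$, put $G=G_0+u$
and
\[
\mathcal E=E(G)-\chi E(\bar g)+\delta^*_GW,\qquad W=\beta_{G_0}u .
\]
Then $\mathcal E$ has order $-N$. Its constant term vanishes, because
$\Sch$ is Ricci-flat. The coefficient of $\eps^j$ is
$\frac12\rho^{-2}P_\Sch u_j$ plus a term in $\OO^{j-N}$ determined by
$u_1,\dots,u_{j-1}$. Here $P_\Sch$ acts along the fibres, as
$\nabla_\Sch^*\nabla_\Sch$ on components with a horizontal index. For
$1\leq j\leq4$ we have $3-N\leq j+2-N<0$. So \eqref{lap} and Corollary
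\ref{solve} determine $u_j$ and normal fields $\Phi_j$ on $Y'$ with
\begin{equation}\label{obstruction}
\mathcal E\in\eps\,\kappa(\Phi)+\eps^5\OO^{5-N},\qquad
\Phi=\Phi_1+\eps\Phi_2+\eps^2\Phi_3+\eps^3\Phi_4 .
\end{equation}
At each point of $Y'$, the $u_j$ and $\Phi_j$ are smooth equivariant
functions of a finite jet of $(b,\rho,F)$ and $Y'$.

\emph{The first obstruction.} Both $\rho^{-2}u_1$ and $\Phi_1$ are linear
in $(\II,F,d\log\rho)$. The reflection $\psi\mapsto-\psi$ reverses $F$
and fixes $\kappa$, so $F$ does not contribute to $\Phi_1$. Let
$\mathbf H=\tr\II$ be the mean curvature vector. Apply
$\frac12\Delta_L-\delta^*\beta$ on $\Sch\times\R^2$ to the horizontal
tensor $-2\chi\ip\II x$. The vertical component of the result is
$\Hess(\chi\ip{\mathbf H}x)$. It differs from $\kappa(\mathbf H)$ by the
Hessian of a function in $\OO^{3-N}$, which is orthogonal to the
divergence-free tensors $\kappa(v)$. Hence
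\begin{equation}\label{phi1}
\Phi_1=\mathbf H+(\text{a term linear in }d\log\rho).
\end{equation}

\emph{The choice of $Y_k$.} Now use the data of Proposition \ref{first}
and $\eps=1/k$. Write $Y'$ as the graph of a normal field $v$ on $Y$,
and identify normal bundles by projection. By \eqref{phi1},
$\Phi(v)=\mathbf H_0(v)+\eps\Psi_k(v)$. Here $\mathbf H_0$ is the mean
curvature for $b_0$, and the $\Psi_k$ are smooth nonlinear differential
operators of fixed order which converge as $k\to\infty$. Start from
$v=0$ and apply $v\mapsto v-J^{-1}\Phi(v)$ four times, using Proposition
\ref{minimal}. Each step gains a factor $\eps$, in every $C^j$ norm. The
result $v=\eps v_k$ satisfies (a) and $\Phi=O(\eps^4)$. So
$\mathcal E\in\eps^5\OO^{5-N}$, and (b) holds by construction.

\emph{The gauge term.} We have $E(\bar g)=O(\eps^\infty)$ and
$\beta_GE(G)=0$. Therefore $\beta_G\delta_G^*W\in\eps^5\OO^{4-N}$. The
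operator $2\beta_G\delta_G^*-\rho^{-2}\nabla_\Sch^*\nabla_\Sch$ maps
$\OO^p$ to $\eps\OO^{p-1}$. Suppose that $W\in\eps^j\OO^{j+1-N}$ with
$1\leq j\leq4$; this is true for $j=1$. Then
$\nabla_\Sch^*\nabla_\Sch W\in\eps^{j+1}\OO^{j-N}$, and this remains so
after $W$ is cut off where $r$ is comparable to $k$. By \eqref{lap},
$W\in\eps^{j+1}\OO^{j+2-N}$ on a smaller tube. Thus
$W\in\eps^5\OO^{6-N}$, and (c) follows. \fine

For an arbitrary $Y'$, the coefficient of $\eps$ in the Bianchi identity
shows that the leading coefficient $W_1$ of $W$ has
$\nabla_\Sch^*\nabla_\Sch W_1=0$, because $\beta\kappa=0$. So $W_1=0$,
and \eqref{obstruction} gives
\begin{equation}\label{anyY}
E(G)\in\eps\,\kappa(\Phi_1)+\eps^2\OO^{2-N}.
\end{equation}

We now define a metric $g''$ on $X_k$. Outside the tube over $Y_k$ it is
$g'_k$. For $r\leq r_0k/2$ it is $G+\chi(g'_k-\bar g)$. In between we
cut off the difference $G-\bar g\in\OO^{2-N}$. By (c) and $N\geq7$, we
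get $E(g'')=O(\eps^5r^{-2})$ with its derivatives. Hence
\begin{equation}\label{error}
\|E(g'')\|_*\leq C\eps^{9/2}.
\end{equation}

Write $P=P_{g''}$. Let $\zeta=\zeta(\eps r)$ be a cut-off function equal
to $1$ for $r\leq r_0k/4$ and supported in $r<r_0k/2$. On its support,
for tensors that need not be circle-invariant,
\begin{equation}\label{expansion}
\rho^2P=P_\Sch+D^*D+\eps P_1+\eps^2P_2 .
\end{equation}
Here $P_j$ is a second order operator in $\nabla_\Sch$ and $D$. The
coefficients of its derivatives of order $i$ lie in $\OO^{j+i-2}$, up to
$O(\eps^\infty)$. Since $d\rho=O(\eps)$, we put the terms containing
$d\rho$ into $P_2$. Then $P_1$ is the sum of a term linear in $\II$,
which is odd under $x\mapsto-x$, and a term linear in $F$, which is odd
under $\psi\mapsto-\psi$. The tensor $\eta$ is even under both
reflections, while $\kappa(v)$ is odd under the first and even under the
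second. So for a function $w$ and normal fields $v,e$ on $Y_k$,
\begin{equation}\label{parity}
\int_\Sch\ip{P_1(\zeta w\eta)}{\zeta\eta}=0,\qquad
\int_\Sch\ip{P_1(\zeta\kappa(v))}{\zeta\kappa(e)}=0 .
\end{equation}

The next lemma identifies the action of $P$ on slowly varying
translations, without computing $P_2$.

\begin{lemma}\label{test}
Let $e$ be a smooth invariant normal field on $Y$, transferred to $Y_k$
by projection. There is an invariant tensor $h_e$, supported in the
support of $\zeta$, with
\[
h_e\in2\zeta\kappa(e)+\eps\OO^{2-N},\qquad
Ph_e\in-2\eps^2\zeta\kappa(Je)+\eps^3\OO^{2-N}+O(\eps^\infty).
\]
\end{lemma}
\dimo Move $Y_k$ in a family of invariant surfaces with parameter $t$
and normal velocity $e$, bounded in $C^\infty$ uniformly in $k$. Identify
their normal bundles smoothly in $t$, and their circle bundles by
parallel transport. This identifies the bundles $\mathcal S$. The
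connection form of the circle bundle changes by $k$ times a bounded
$1$-form on $Y_k$, which has bounded length for $G^0$. So the frames
used above change by tensors in $\OO^0$, and all the expansions may be
differentiated in $t$. Let $G_t$ be the resulting metrics, and denote
the derivative at $t=0$ by a dot.

Let $\iota_t$ be the embeddings of the region $r>r_h$ into $U_k$, and
$\Xi_0$ their velocity, viewed as a vector field on the tube. The
components of $\eps\Xi_0$ are smooth functions of $(y,\eps x)$. At
$x=0$ they are those of the constant vertical field $e$. Hence
$\eps\Xi_0-e\in\eps\OO^1$. Put
\[
\Xi=\nabla_\Sch\hat x_e+\chi(\eps\Xi_0-e),\qquad
h_1=\Lie_\Xi G-\eps\dot G .
\]
Where $\chi=1$, write $G_t=\iota_t^*\bar g+q_t$. Then
$q,\dot q\in\OO^{2-N}$, the tensor $q$ equals
$g_\Sch-|dx|^2-d\psi^2$ modulo $\eps\OO^{3-N}$, and
\[
h_1=\Lie_{\Xi-\eps\Xi_0}G+\Lie_{\eps\Xi_0}q-\eps\dot q,\qquad
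\Xi-\eps\Xi_0=\nabla_\Sch\hat x_e-e\in\OO^{2-N}.
\]
It follows that $h_1\in2\kappa(e)+\eps\OO^{2-N}$, both there and where
$r$ is bounded. By \eqref{phi1}, $\Phi_1=O(\eps)$ and
$\dot\Phi_1=Je+O(\eps)$ at $t=0$. So Proposition \ref{formal}(c) and
\eqref{anyY} give
\[
E'_G(h_1)=\Lie_\Xi E(G)-\eps\,\partial_tE(G_t)
\in-\eps^2\kappa(Je)+\eps^3\OO^{2-N}.
\]
Next, $\beta_Gh_1\in\eps\OO^{1-N}$. Two successive applications of
\eqref{lap}, with $p=3-N$ and $p=4-N$, give $W'\in\eps\OO^{3-N}$ such
that $h_2=h_1+\delta^*W'$ has $\beta_Gh_2\in\eps^3\OO^{3-N}$. By
\eqref{linear},
\[
P_Gh_2=2E'_G(h_1)+\Lie_{W'}E(G)+2\delta^*\beta_Gh_2
\in-2\eps^2\kappa(Je)+\eps^3\OO^{2-N}.
\]
Take $h_e=\zeta h_2$. The derivatives of $\zeta$ contribute terms of
size $\eps^{N+1}$ where $r$ is comparable to $k$, and these lie in
$\eps^3\OO^{2-N}$. \fine

\section{The existence theorem}

Let $\mu$ run over the eigenvalues of the Laplacian of $(Y_k,b)$ on
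invariant functions. Given $c_0>0$, call $k$ \emph{nonresonant} if
\begin{equation}\label{nonres}
|\eps^2\mu-\lambda|\geq c_0\eps\quad\text{for all }\mu .
\end{equation}

\begin{lemma}\label{many}
There is $c_0>0$ such that, for every large $k\in4\Z$, at least one of
$k$ and $k+4$ is nonresonant.
\end{lemma}
\dimo Let $L_k$ be the distance in $Y_k$ from a pole to the equator, and
write the metric as $dt^2+a(t)^2d\varphi^2$. Invariant functions are
functions of $t\in[0,L_k]$ with a Neumann condition at $L_k$, where
$a'=0$. Conjugation by $\sqrt a$ turns the Laplacian into
$-\partial_t^2-1/(4t^2)+O(1)$, uniformly in $k$. The same holds for the
round hemisphere with the same $L_k$. By the min-max principle,
\[
\mu_j=(\pi/L_k)^2\bigl(j+\tfrac14\bigr)^2+O(1),\qquad j\geq0 .
\]
So \eqref{nonres} holds for some $c_0$ if
$\nu_k=k\sqrt\lambda L_k/\pi-\frac14$ stays at a fixed distance from
$\Z$. By Propositions \ref{first} and \ref{formal}(a), $k(L_k-L)$
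converges. Hence $\nu_{k+4}-\nu_k\to4\sqrt\lambda L/\pi$, which is not
an integer by Lemma \ref{length}. \fine

Fix a nonzero, nonnegative, compactly supported function $\chi_0(r)$ on
$\Sch$. Every invariant tensor on $X_k$ can be written uniquely as
\[
h=\zeta\bigl(\kappa(v)+w\eta\bigr)+h^\perp,
\]
where $v$ is a normal field and $w$ a function on $Y_k$, and on every
fibre of the tube
\begin{equation}\label{orth}
\int_\Sch\ip{h^\perp}{\zeta\eta}=0,\qquad
\int_\Sch\ip{h^\perp}{\chi_0\kappa(e)}=0\quad\text{for all }e .
\end{equation}
Let $|\cdot|_{j,\alpha}$ be the H\"older norms on $(Y_k,k^2b)$. As
$\kappa$ and $\eta$ decay fast, $\|h\|$ is uniformly equivalent to
$|v|_{2,\alpha}+|w|_{2,\alpha}+\|h^\perp\|$.

\begin{lemma}\label{perp}
For large $k$ we have $\|h^\perp\|\leq C(\|Ph\|_*+\eps\|h\|)$.
\end{lemma}
\dimo By \eqref{expansion}, $P\bigl(\zeta(\kappa(v)+w\eta)\bigr)$ is the
sum of a term $\zeta a$, where $a$ takes values in $\NN$, and a term of
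norm at most $C\eps\|h\|$. So it suffices to show that
$\|h^\perp\|\leq C\|f\|_*$ whenever $f=Ph^\perp+\zeta a$ with $a$ an
$\NN$-valued section.

Pair this equation on each fibre with the tensors in \eqref{orth}. The
term $D^*Dh^\perp$ drops out, and $P_\Sch$ can be moved to the other
side. This gives
\[
|a|_{0,\alpha}\leq C\bigl(\|f\|_*+
\sup r^{1/2}|h^\perp|_{C^{0,\alpha}}+\eps\|h^\perp\|\bigr).
\]
With \eqref{schauder} and interpolation we get
\[
\|h^\perp\|+|a|_{0,\alpha}\leq C\bigl(\|f\|_*+\sup r^{1/2}|h^\perp|\bigr).
\]
Now argue by contradiction as in Proposition \ref{first}. Since
$r^{5/2}|a|\leq Cr^{7/2-N}$, the term $\zeta a$ disappears from every
limit in which $r\to\infty$. Cases 1--3 go through unchanged; in case 3
there is also a removable singularity over $Y$. Case 2 has an analogue
on $(\R^N\setminus0)\times\R^2$, which is excluded in the same way. The
last possibility is a nonzero limit on $\Sch\times\R^2$. By Proposition
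\ref{liouville}(b) it takes values in $\NN$, contrary to \eqref{orth}.
\fine

\begin{prop}\label{inverse}
For large nonresonant $k$ we have $\|h\|\leq C\eps^{-2}\|Ph\|_*$.
\end{prop}
\dimo Suppose that along a sequence $\|h\|=1$, while $f=Ph$ has
$\|f\|_*=o(\eps^2)$. By Lemma \ref{perp}, $\|h^\perp\|=O(\eps)$. We show
that $v$ and $w$ tend to zero uniformly. Then $\sup r^{1/2}|h|\to0$,
which contradicts \eqref{schauder}. Below, $\Delta$, $\nabla$ and the
Sobolev norms refer to $(Y_k,b)$.

\emph{The projected equations.} Pair $\rho^2Ph=\rho^2f$ on each fibre
with $\zeta\eta$. By \eqref{expansion}, \eqref{parity} and \eqref{orth}
we get, pointwise on $Y_k$,
\begin{equation}\label{weq}
(\eps^2\Delta-\lambda)w=\eps\ip{\mathbf a}v+
O(\eps)\bigl(|Dv|+|D^2v|\bigr)+O(\eps^2),
\end{equation}
where $\mathbf a$ is an invariant normal field, bounded in $C^1$.

Put $c_k=\int_\Sch\zeta^2|\kappa(e)|^2$ for a unit vector $e$. This has
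a positive limit. Define a normal field $\tilde v$ by
$c_k\ip{\tilde v}e=\int_\Sch\ip h{\zeta\kappa(e)}$ for all $e$. The
density $|\kappa(e)|\,d\vol_\Sch$ is $O(1)\,dr$, and
$|D^jh^\perp|\leq C\eps r^{-1/2-j}$ for $j\leq2$. Therefore
\begin{equation}\label{vtilde}
\tilde v-v=O(\eps^{1/2}),\qquad D^j(\tilde v-v)=O(\eps)\quad(j=1,2).
\end{equation}
Now pair the equation with $\zeta\kappa(e)$. The term $D^*Dh$ gives
$c_k\eps^2\nabla^*\nabla\tilde v$. The tensor $P_\Sch(\zeta\kappa(e))$
has size $\eps^{N+1}$ and is supported where $r$ is comparable to $k$,
so $P_\Sch h$ contributes $O(\eps^{5/2})$. The terms $\eps P_1h^\perp$,
$\eps^2P_2h$ and $f$ contribute $O(\eps^2)$. By \eqref{parity},
\begin{equation}\label{veq}
\eps^2\nabla^*\nabla\tilde v=O(\eps)\bigl(|w|+|Dw|+|D^2w|\bigr)+O(\eps^2).
\end{equation}

\emph{Sobolev bounds.} Put $[w]=\sum_{j\leq2}\|D^jw\|_{L^2}$. Condition
\eqref{nonres} implies
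\[
\frac{1+\eps^2\mu}{|\eps^2\mu-\lambda|}\leq
C\min\bigl(\eps^{-1},\,1+\sqrt\mu\bigr).
\]
Use the second bound for the term $\eps\ip{\mathbf a}v$ in \eqref{weq},
and the first for the other terms. With \eqref{vtilde} this gives
\[
[w]\leq C\bigl(\eps\|v\|_{H^1}+\|D^2v\|_{L^2}+\eps\bigr)
\leq C\eps\bigl(\|\tilde v\|_{H^1}+\eps\|\tilde v\|_{H^2}+1\bigr).
\]
By \eqref{veq}, and since $\tilde v$ is bounded,
$\|\tilde v\|_{H^2}\leq C(\eps^{-1}[w]+1)$. Combining the two
inequalities and interpolating, we find
\[
\|\tilde v\|_{H^2}\leq C,\qquad [w]\leq C\eps .
\]

\emph{The function $w$.} As $Y_k$ is a surface, the last bound says that
$w$ is bounded in $L^2(Y_k,k^2b)$. It is also bounded in the norm
$|\cdot|_{2,\alpha}$. By \eqref{weq}, any pointed limit of $w$ on
$(Y_k,k^2b)$ is an $L^2$ solution of $\Delta w=\lambda w$ on $\R^2$.
Such a solution is zero, as one sees from its Fourier transform. So
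$w\to0$ uniformly.

\emph{The field $v$.} Along a subsequence $\tilde v$, and hence $v$,
converges uniformly to an invariant normal field $v_\infty$ on $Y$. Let
$h_e$ be as in Lemma \ref{test}. Since $P$ is self-adjoint,
\[
\eps^2\int\ip h{Ph_e}=\eps^2\int\ip f{h_e},
\]
where we integrate over the tube; the factor $\eps^2$ normalizes the
area of $Y_k$. The right side is $o(\eps^2)$, because
$|h_e|\leq Cr^{1-N}$. On the left, $h^\perp$ contributes at most
\[
C\int_1^k\eps r^{-1/2}(\eps^2+\eps^3r)\,dr=O(\eps^{5/2}),
\]
and $\zeta w\eta$ contributes $o(\eps^2)$. The term $\zeta\kappa(v)$
contributes $-2\eps^2\bigl(c_k\int_Y\ip{v_\infty}{Je}+o(1)\bigr)$. Hence
$\int_Y\ip{v_\infty}{Je}=0$ for all smooth invariant $e$. By Proposition
\ref{minimal}, $v_\infty=0$. \fine

\begin{teo}\label{existence}
For every large nonresonant $k$ there is a metric $g''_k$ on $X_k$ with
$\Ric(g''_k)=2\eps^2g''_k$ and $\|g''_k-g''\|\leq C\eps^{5/2}$.
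\end{teo}
\dimo Apply Lemma \ref{perturb} with $M=C\eps^{-2}$, as given by
Proposition \ref{inverse}. By \eqref{error},
$M^2\|E(g'')\|_*\leq C\eps^{1/2}$, which tends to zero. \fine

\section{Applications}

\dimo[ of Theorem \ref{main}] By Lemma \ref{many} there are infinitely
many nonresonant $k$. For those that are large put $g_k=\eps^2g''_k$.
Then $\Ric(g_k)=2g_k$, and $X_k$ is the standard sphere by Proposition
\ref{topology}. Where $r\geq k^{1/2}$, the metric $g_k$ agrees with
$b_0+\vartheta_k^2$ up to a factor $1+o(1)$. The rest of $X_k$ has
volume $o(\eps)$. The circles have length $2\pi\eps$ and $\sigma$ halves
the volume, so
\[
k\cdot\vol(X_k,g_k)\longrightarrow\pi\vol(B,b_0).
\]
\fine

\dimo[ of Corollary \ref{all}] For $5\leq n\leq9$ this is B\"ohm's
theorem \cite{bohm}. Let $n\geq10$. The metrics $g_k$ have the same
Einstein constant and infinitely many different volumes. Thus the total
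scalar curvature, normalized to unit volume, takes infinitely many
values on them. This quantity is invariant under homotheties, and it is
locally constant on the moduli space of Einstein metrics
\cite[12.52]{besse}. \fine

\begin{remark}
The assumption $n\geq10$ enters in three places: in Proposition
\ref{spectrum}, in the square integrability of $r^{3-N}$ on $\Sch$, and
in the four steps of the expansion in Section \ref{approx}. The
topological construction does not need it in full, and we have not tried
to lower the bound, since dimensions five to nine are covered by
\cite{bohm}. Nothing is claimed here about $S^4$ or about exotic
spheres.
\end{remark}

\end{document}
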